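\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Optimal and uniform-in-time bounds for many-body fluctuations around nonlinear Schr\"odinger dynamics}
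\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study three-dimensional Bose gases with interaction $N^{3\beta-1}V(N^\beta x)$ for all $0<\beta\le1$, including the Gross-Pitaevskii regime. We show that a Bogoliubov dynamics approximates the many-body evolution in Fock space norm with an error of order $N^{-1/2}$, uniformly in time. This rate is optimal. For factorized $N$-particle data, which carry no correlations, we obtain the rate $N^{-1/2+\delta}$ for every $\delta>0$, again uniformly in time.
\end{abstract}

\section{Introduction}

A Bose-Einstein condensate released from a trap evolves, to leading order, according to a nonlinear Schr\"odinger equation. To approximate the many-body wave function in norm, one must also follow the excitations of the condensate. Bogoliubov theory predicts that their dynamics has a quadratic generator. In this paper we determine the size of the error in this prediction.

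On the Fock space $\cF=\bigoplus_{j\ge0}L^2_s(\bR^{3j})$, with vacuum $\Omega$, number operator $\cN$ and kinetic energy $\cK=d\Gamma(-\Delta)$, we consider
\[
\cH_N=\cK+\frac12\int dxdy\,V_N(x-y)\,a_x^*a_y^*a_ya_x,\qquad V_N(x)=N^{3\beta-1}V(N^\beta x).
\]
A condensate with orbital $\ph$ is created by $W(\sqrt N\ph)$, where $W(h)=\exp(a^*(h)-a(h))$.

In the mean field regime $\beta=0$, norm approximations go back to \cite{Hepp,GV}. Nam, Rademacher and Soffer \cite{NRS} recently obtained the rate $N^{-1/2}$ uniformly in time, for factorized data and decreasing potentials. See \cite{BBM} for confined gases.

For $\beta>0$ the interaction becomes singular. The range $\beta<1/2$ was treated in \cite{GM,NN}, and the range $\beta<2/3$ by means of the Hartree-Fock-Bogoliubov equations; see \cite{CZ}. Global estimates for those equations are proved in \cite{CDGMZ,Hu}. Boccato, Cenatiempo and Schlein \cite{BCS} covered all $0<\beta<1$. They considered data $W(\sqrt N\ph)T\xi$, where the Bogoliubov transformation $T$ implements correlations and $\xi$ has bounded expectations of $\cK^2+\cN^2$ and of the potential energy. Their bound on the norm of the error is
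\begin{equation}\label{eq:old}
CN^{-\min(\beta,1-\beta)/4}\exp(c_1\exp(c_2|t|)).
\end{equation}
An $N$-particle version, with essentially the same rate, is given in \cite{BNNS}.

The Gross-Pitaevskii regime $\beta=1$ was reached by Caraci, Oldenburg and Schlein \cite{COS}. For correlated $N$-particle data with bounded expectation of $\cK^2+\cN^6$, they proved the rate $N^{-1/8}$, again with a double exponential in time. They left open whether an explicit rate holds for data without correlations. The recent work \cite{CZW} contains finer comparisons on compact time intervals, but with a reference dynamics that is not quadratic.

We now describe our approximation. Let $f$ solve $(-2\Delta+V_N)f=0$ with $f\to1$ at infinity, and put $\omega=1-f$ and $U=NV_Nf$. We suppress the dependence of these and the following objects on $N$. The condensate evolves by
\begin{equation}\label{eq:NLS}
i\partial_t\ph_t=-\Delta\ph_t+(U*|\ph_t|^2)\ph_t,\qquad\ph_0=\ph .
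\end{equation}
We write $W_t=W(\sqrt N\ph_t)$ and $g_t(x,y)=U(x-y)\ph_t(x)\ph_t(y)$. Let $\bU(t)$, with $\bU(0)=1$, be the unitary evolution generated by
\[
\begin{split}
\bH(t)=\;&\cK+\int dx\,(U*|\ph_t|^2)(x)\,a_x^*a_x+\int dxdy\,U(x-y)\ph_t(x)\overline{\ph_t(y)}\,a_x^*a_y\\
&+\frac12\int dxdy\,\big[g_t(x,y)a_x^*a_y^*+\text{h.c.}\big].
\end{split}
\]
This is the usual Bogoliubov Hamiltonian with $V_N$ replaced by $V_Nf$, a substitution familiar from the physics literature. We also need the phase
\[
\mu(t)=-\frac{N^2}2\int dxdy\,(V_Nf^2)(x-y)|\ph_t(x)|^2|\ph_t(y)|^2 .
\]
Correlations are described by
\[
k_t=-(1-\Delta_x-\Delta_y)^{-1}g_t,\qquad B_t=\frac12\int dxdy\,\big[k_t(x,y)a_x^*a_y^*-\text{h.c.}\big],\qquad T_t=e^{B_t}.
\]
The quantity to be estimated is
\[
E_N(t)\xi=e^{-it\cH_N}W_0T_0\,\xi-e^{-i\int_0^t\mu}\,W_t\,\bU(t)\,T_0\,\xi .
\]
The unitary $T_0$ only serves to parametrize the initial data. We measure the size of $\xi$ with
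\[
\cM=\cN+1,\qquad\cD=\cM^3(\cK+\cM^3)^{1/4}.
\]

\begin{theorem}\label{thm:1}
Let $V\in L^2(\bR^3)$ be non-negative, radial and compactly supported. Let $0<\beta\le1$, and let $\ph\in H^4(\bR^3)$ with $\|\ph\|_2=1$. Fix $0<\gamma\le1$ and $\theta>\gamma$. There are $C,N_0$ such that
\begin{equation}\label{eq:main}
\|E_N(t)\xi\|\le Ce^{C\sqrt{|t|}}\,N^{-\gamma/2}\,\|\cD^\theta\xi\|
\end{equation}
for all $N\ge N_0$, $t\in\bR$ and $\xi\in D(\cD^\theta)$. If in addition $\ph\in W^{2,1}(\bR^3)$, then \eqref{eq:main} holds without the factor $e^{C\sqrt{|t|}}$.
\end{theorem}

By Young's inequality, $\cD^{2\theta}\le C(\cK+\cM^m)$ if $\theta\le\min(2m/(m+12),2m/15)$. In particular, for $\ph\in H^4\cap W^{2,1}$,
\begin{equation}\label{eq:opt}
\langle\xi,(\cK+\cM^{13})\xi\rangle\le C\quad\Longrightarrow\quad\sup_{t\in\bR}\|E_N(t)\xi\|\le CN^{-1/2}.
\end{equation}
With $\cM^6$ or $\cM^2$ in place of $\cM^{13}$, the rate is $N^{-1/3+\delta}$ or $N^{-2/15+\delta}$, respectively, for every $\delta>0$. The data of \cite{BCS} satisfy the last of these conditions (Lemma \ref{lm:BCS}). Hence, under exactly the assumptions of \cite{BCS}, Theorem \ref{thm:1} improves both factors in \eqref{eq:old}, for every $\beta$.

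The approximation also holds at fixed particle number. Let $P_N={\bf 1}(\cN=N)$. Then $P_NW_0\Omega=c_N\ph^{\otimes N}$, where $c_N=e^{-N/2}N^{N/2}/\sqrt{N!}\simeq(2\pi N)^{-1/4}$.

\begin{theorem}\label{thm:2}
Both statements of Theorem \ref{thm:1} remain true with $\|E_N(t)\xi\|$ replaced by $c_N^{-1}\|P_NE_N(t)\xi\|$ and $\|\cD^\theta\xi\|$ replaced by $\|\cM\cD^\theta\xi\|$. Moreover, if $\ph\in H^4\cap W^{2,1}$ and $\delta>0$, then for $N$ large
\begin{equation}\label{eq:flat}
\sup_{t\in\bR}\Big\|e^{-it\cH_N}\ph^{\otimes N}-c_N^{-1}e^{-i\int_0^t\mu}P_NW_t\bU(t)\Omega\Big\|\le C_\delta N^{-1/2+\delta}.
\end{equation}
\end{theorem}

For $\beta=1$, \eqref{eq:flat} gives an explicit rate for uncorrelated data, as asked for in \cite{COS}. Our last theorem shows that the rate in \eqref{eq:opt} and the regularity required in \eqref{eq:main} are sharp.

\begin{theorem}\label{thm:3}
Let $V\neq0$, $\beta$ and $\ph$ be as in Theorem \ref{thm:1}.
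\begin{itemize}
\item[i)] For every sufficiently small $t>0$ there are $c>0$ and normalized $\xi_N$, with $\langle\xi_N,(\cK+\cM^m)\xi_N\rangle\le C_m$ for all $m$, such that $\|E_N(t)\xi_N\|\ge cN^{-1/2}$ for $N$ large.
\item[ii)] If $\beta=1$, then \eqref{eq:main} is false for $\theta<\gamma$.
\end{itemize}
\end{theorem}

We do not settle the endpoint $\theta=\gamma$, and we do not know whether $\delta$ can be removed from \eqref{eq:flat}. The powers of $\cM$ in $\cD$ are not optimized. In particular, under the weaker hypothesis $\langle\cK+\cN\rangle\le C$ of \cite{BNNS}, we do not improve the exponent of $N$ for all $\beta$.

The proofs in \cite{BCS,BNNS,COS} rest on Gronwall estimates for the energy of the exact fluctuation dynamics. Here we use only its unitarity. We construct an approximate solution whose residual is small in $L^1(dt;\cF)$, by solving the scattering problem among the excitations with a many-body Birman-Schwinger operator. At frequencies much smaller than $N^2$ and for few excitations, this operator is close to a non-negative one, so no smallness of $V$ is needed.

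Several ingredients are borrowed. The conjugation with $T_t$ comes from \cite{BdOS,BCS}, following \cite{GMM}. Completing the square in the interaction is related to \cite{NNRT,BK}. The resolvent bounds are low-energy versions of the smoothing estimates of Kato \cite{Kato} and Iorio and O'Carroll \cite{IO}; Kato smoothing was applied to mean field limits in \cite{FKS}. The projection on $N$ particles follows an idea of \cite{CLS}.

\section{The Fluctuation Dynamics}

We set $\rho(t)=\|\ph_t\|_{W^{2,\infty}}$. By Proposition \ref{prop:NLS}, $\rho$ is bounded in $L^2\cap L^\infty(\bR)$ uniformly in $N$, and also in $L^1(\bR)$ if $\ph\in W^{2,1}$. We use repeatedly that
\[
\|V_N\|_1\le CN^{-1},\qquad\|V_N\|_2\le CN^{1/2},\qquad0\le f\le1,\qquad\omega=(8\pi|\cdot|)^{-1}*(V_Nf).
\]

For a positive combination $b(\cM)$ of powers of $\cM$, we write $O=\cO(b(\cM))$ if $O$ changes the number of particles by at most four and
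\[
\|\cM^mO\psi\|\le C_m\|\cM^mb(\cM)\psi\|\qquad\text{for all }m\ge0 .
\]
The same then holds for $O^*$. For example, $\int h(x,y)a_x^*a_y^*=\cO(\|h\|_2\cM)$ and $d\Gamma(h)=\cO(\|h\|_{\rm op}\cM)$. If $O=\cO(\kappa\cM)$ is symmetric, then $\pm i[O,\cM^{2m}]\le C_m\kappa\cM^{2m}$. Since $\|k_t\|_2\le C$ by Lemma \ref{lm:k}, Gronwall's lemma gives
\begin{equation}\label{eq:TN}
\|\cM^me^{\sigma B_t}\psi\|\le C_m\|\cM^m\psi\|,\qquad|\sigma|\le1 .
\end{equation}
For fixed $N$, the operators $W_t$, $T_t$ and the quadratic evolutions below are well defined and preserve $\bigcap_mD(\cM^m(\cK+1))$. This is standard; see \cite{GV,LNS,BCS}. Operator identities are understood on this domain.

With $c(t)=\frac12\Re\langle g_t,k_t\rangle$, we define
\[
\cU_N(t)=e^{i\int_0^t(\mu+c)}\,T_t^*W_t^*e^{-it\cH_N}W_0T_0,\qquad\cU_2(t)=e^{i\int_0^tc}\,T_t^*\bU(t)T_0,
\]
and we denote their generators by $\cL(t)$ and $\cL_2(t)$. Thus $E_N(t)=e^{-i\int_0^t(\mu+c)}W_tT_t(\cU_N(t)-\cU_2(t))$. Theorems \ref{thm:1} and \ref{thm:2} follow from the next proposition, which is proved in Section \ref{s:comp}.

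\begin{prop}\label{prop:main}
Fix $0<\delta\le1/2$ and let $N$ be large. Let $n\ge1$ and $\Lambda\ge n^3$ satisfy
\[
\eps:=n^3\Lambda^{1/4}N^{-1/2}\le N^{-\delta},
\]
and let $\xi={\bf 1}(\cM\le n){\bf 1}(\cK\le\Lambda)\xi$ be normalized. Let $t_0\ge1$ and $\Theta=\int_{-2t_0}^{2t_0}\rho\,dt$. Then there is a continuously differentiable $t\mapsto\psi_t\in D(\cK)$, with bounded particle number, such that for all $m\ge0$
\[
\sup_{|t|\le t_0}\|\cM^m(\psi_t-\cU_2(t)\xi)\|+\int_{-t_0}^{t_0}\|\cM^m(i\partial_t-\cL(t))\psi_t\|\,dt\le C_me^{C_m\Theta}n^m\eps .
\]
The constants and the threshold for $N$ do not depend on $n,\Lambda,\xi,t_0$.
\end{prop}

\begin{lemma}\label{lm:PN}
We have $\|P_NW_t\psi\|\le CN^{-1/4}\|\cM\psi\|$.
\end{lemma}

\begin{proof}
Write $P_N=(2\pi)^{-1}\int_{-\pi}^\pi e^{i\alpha(\cN-N)}d\alpha$ and put $h_\alpha=\sqrt N(e^{i\alpha}-1)\ph_t$. Then
\[
\|P_NW_t\psi\|^2\le\int_{-\pi}^\pi|\langle\psi,W(h_\alpha)e^{i\alpha\cN}\psi\rangle|\,d\alpha .
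\]
Using $[a(h),W(h)]=\|h\|_2^2W(h)$ twice, we bound the integrand by $C(1+N\alpha^2)^{-1}\|\cM\psi\|^2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
Take $t_0=1+|t|$. Then $\Theta\le C\sqrt{t_0}$, and $\Theta\le C$ if $\ph\in W^{2,1}$. Let $\xi,\psi$ be as in Proposition \ref{prop:main}, let $R_s=(i\partial_s-\cL(s))\psi_s$, and let $P\in\{1,P_N\}$. Since $P$ commutes with $\cH_N$, Duhamel's formula gives
\[
\|PE_N(t)\xi\|\le\|PW_0T_0(\psi_0-\xi)\|+\|PW_tT_t(\psi_t-\cU_2(t)\xi)\|+\int_{-t_0}^{t_0}\|PW_sT_sR_s\|\,ds .
\]
With Lemma \ref{lm:PN} and \eqref{eq:TN}, we obtain
\begin{equation}\label{eq:block}
\|E_N(t)\xi\|+n^{-1}N^{1/4}\|P_NE_N(t)\xi\|\le Ce^{C\Theta}\eps .
\end{equation}
If $\eps>N^{-\delta}$, the left side is still bounded by $Ce^{C\Theta}$. This follows from unitarity, Lemma \ref{lm:PN} and the first bound in Proposition \ref{prop:growth}.

Choose $\theta'\in(\gamma,\theta)$ and $\delta>0$ with $\theta'(1-2\delta)\ge\gamma$, and put $d=n^3\Lambda^{1/4}$. If $\eps\le N^{-\delta}$, then $\eps\le\eps^\gamma\le N^{-\gamma/2}d^{\theta'}$. Otherwise $d\ge N^{1/2-\delta}$, so $1\le N^{-\gamma/2}d^{\theta'}$. In both cases the left side of \eqref{eq:block} is at most $Ce^{C\Theta}N^{-\gamma/2}d^{\theta'}$.

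We decompose a general $\xi$ according to the dyadic sizes $n=2^i$ of $\cM$ and $\Lambda=2^ln^3$ of $\cK+\cM^3$, with $i,l\ge0$. On each piece $\cD$ is comparable with $d$, and $\sum_{i,l}d^{\theta'-\theta}<\infty$. This proves Theorem \ref{thm:1} and the first part of Theorem \ref{thm:2}.

For \eqref{eq:flat}, take $\xi=T_0^*\Omega$, $\theta<1$ and $\theta/2<\sigma<1/2$. For $m$ large, $\cM^2\cD^{2\theta}\le C(\cK^\sigma+\cM^m)$. Moreover $\cK^\sigma\le d\Gamma((-\Delta)^\sigma)$, whose expectation in $\xi$ equals $\||\nabla_x|^\sigma\sinh_{k_0}\|_2^2$. This is bounded by Lemma \ref{lm:k}. Hence $\|\cM\cD^\theta\xi\|\le C$, and every $\gamma<1$ is allowed.
\end{proof}

\section{The Generator of the Fluctuation Dynamics}

Let $\cG$ be the space of square integrable $\cF$-valued functions of $(x,y)\in\bR^6$ that are symmetric in $x,y$. We count $x,y$ as two additional particles. The $j$-particle sector of $\cG$ is thus a subspace of $L^2(\bR^{3j})$, with $(x_1,x_2)=(x,y)$. Functions such as $f$, $\omega$ and $v=\sqrt{V_N}$ act on $\cG$ by multiplication in the variable $r=x-y$. We write $\|G\|_r$ for the $L^2$-norm of $G$ in $(x+y)/2$ and the remaining variables, at fixed $r$. We define
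\[
(A\psi)(x,y)=2^{-1/2}\,v(x-y)\,a_xa_y\psi,\qquad\Sigma(z)=A(\cK-z)^{-1}A^* .
\]
The operator $A$ maps from $\cF$ to $\cG$, preserves the number of particles, and satisfies $\cH_N=\cK+A^*A$.

\begin{theorem}\label{thm:gen}
There are operators $Q(t)$ on $\cF$ and $Y(t),Z(t)$ from $\cF$ to $\cG$ such that, with $X=Y+Z$,
\begin{equation}\label{eq:gen}
\cL_2=\cK+Q,\qquad\cL=\cK+Q+(A+X)^*(A+X)-Y^*fY .
\end{equation}
They satisfy
\begin{gather}
Q=\cO(\rho\cM),\qquad\dot Q=\cO(\rho\cM^2),\label{eq:Q}\\
Y,\dot Y=\cO(\rho\cM^{1/2}),\qquad Z,\dot Z=\cO(\rho N^{-1/2}\cM),\label{eq:YZ}\\
A^*X,\;A^*\dot X=\cO\big(\rho N\cM^{3/2}+\rho N^{1/2}\cM^2\big),\label{eq:AX}
\end{gather}
and, for all $m\ge0$,
\begin{equation}\label{eq:key}
\|\cM^m(\Sigma(-1)f-\omega)Y\psi\|\le C_m\,\rho\,\big\|\cM^{m+5/2}(N^{-1}\cK^{1/2}+N^{-1/2})\psi\big\| .
\end{equation}
\end{theorem}

We prove the theorem in the next three subsections, omitting the index $t$.

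\subsection{Analysis of $W^*\cH_NW$}

We have
\[
W^*a_xa_yW=Nf(x-y)\ph(x)\ph(y)+{\sf y}_{xy}+{\sf z}_{xy},
\]
where
\[
{\sf y}_{xy}=\sqrt N(\ph(x)a_y+\ph(y)a_x),\qquad{\sf z}_{xy}=a_xa_y+N\omega(x-y)\ph(x)\ph(y).
\]
Moreover,
\[
-iW^*\dot W=-\sqrt N\big(a^*(i\dot\ph)+a(i\dot\ph)\big)-N\langle\ph,i\dot\ph\rangle .
\]
We expand the interaction in $W^*\cH_NW-iW^*\dot W$ accordingly. The cross terms between $Nf\ph\ph$ and ${\sf y}$ equal $\sqrt Na^*((U*|\ph|^2)\ph)+\text{h.c.}$ By \eqref{eq:NLS}, they cancel the linear terms coming from $\cK$ and from $\dot W$. The cross terms between $Nf\ph\ph$ and ${\sf z}$ give a constant and the operator $\mathcal P_g$, where
\[
\mathcal P_h=\frac12\int dxdy\,\big[h(x,y)a_x^*a_y^*+\text{h.c.}\big].
\]
The constants add up to $N\int U\,(f/2+\omega-1)\,|\ph(x)|^2|\ph(y)|^2=\mu$. With the notation $|O|^2=O^*O$, we arrive at
\begin{equation}\label{eq:square}
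\begin{split}
W^*\cH_NW-iW^*\dot W&=\mu+\cK+\mathcal P_g+\frac12\int dxdy\,V_N(x-y)\,|{\sf y}_{xy}+{\sf z}_{xy}|^2,\\
\bH&=\cK+\mathcal P_g+\frac12\int dxdy\,(V_Nf)(x-y)\,|{\sf y}_{xy}|^2 .
\end{split}
\end{equation}

\subsection{Analysis of the interaction}

Let $p=\cosh_k-1$ and $s=\sinh_k$, where
\[
\cosh_k=\sum_{l\ge0}\frac{(k\bar k)^l}{(2l)!},\qquad\sinh_k=\sum_{l\ge0}\frac{(k\bar k)^lk}{(2l+1)!} .
\]
Then $T^*a_xT=a_x+e_x$ with $e_x=\int dz\,(p(x,z)a_z+s(x,z)a_z^*)$. Since $[a_x,e_y]=s(x,y)$, we find
\[
T^*{\sf z}_{xy}T=a_xa_y+{\sf m}_{xy},\qquad{\sf m}_{xy}=e_xa_y+e_ya_x+e_xe_y+b(x,y),
\]
where $b(x,y)=s(x,y)+N\omega(x-y)\ph(x)\ph(y)$. We define
\[
Y=2^{-1/2}\,v\,T^*{\sf y}T,\qquad Z=2^{-1/2}\,v\,{\sf m}.
\]
By \eqref{eq:square}, $\cL-\cL_2=(A+X)^*(A+X)-Y^*fY$.

Lemma \ref{lm:k} bounds both $\sup_x\|e_x\psi\|$ and $(\int dx\,\|e_x\psi\|^2)^{1/2}$ by $C\rho\|\cM^{1/2}\psi\|$. It also gives $\sup_r\|b\|_r\le C\rho$. Hence
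\[
\sup_r\|T^*{\sf y}T\psi\|_r\le C\rho\sqrt N\|\cM^{1/2}\psi\|,\qquad\sup_r\|{\sf m}\psi\|_r\le C\rho\|\cM\psi\| .
\]
The same bounds hold for the time derivatives, because $\|\dot\ph\|_\infty\le C\rho$. Now \eqref{eq:YZ} and \eqref{eq:AX} follow from
\[
\|vG\|\le\|V_N\|_1^{1/2}\sup_r\|G\|_r,\qquad\|A^*vG\|\le\|V_N\|_2\sup_r\|\cM G\|_r .
\]

To prove \eqref{eq:key}, it suffices to consider $\psi$ with $j$ particles. We apply Lemma \ref{lm:static} to the two components of $G=T^*{\sf y}T\psi$, which have $j+1$ and $j+3$ particles. A derivative of $G$ falls on $\ph$, on $\psi$, or on one of the kernels $p,s$, whose gradients have $L^2$-norm at most $C\sqrt N$. Therefore
\[
\sup_r\big(\|G\|_r+\|\nabla G\|_r\big)\le C\rho\sqrt N\,(j+1)^{1/2}\big(\|\cK^{1/2}\psi\|+\sqrt N\|\psi\|\big),
\]
and \eqref{eq:key} follows.

\subsection{Analysis of the quadratic part}

The definition of $k$ and the commutation relations give
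\[
[\cK,B]=-\mathcal P_g-\mathcal P_k,\qquad[\mathcal P_g,B]=d\Gamma(k\bar g+g\bar k)+2c .
\]
We apply the fundamental theorem of calculus twice to $e^{-\sigma B}\cK e^{\sigma B}$ and $e^{-\sigma B}\mathcal P_ge^{\sigma B}$. This shows that $\cL_2=T^*\bH T-iT^*\dot T-c$ equals $\cK+Q$, with
\[
Q=Y^*fY+\int_0^1d\sigma\,e^{-\sigma B}\Big[\sigma\,d\Gamma(k\bar g+g\bar k)-\mathcal P_k-i\dot B\Big]e^{\sigma B}.
\]
This operator is quadratic, so it changes $\cN$ by at most two. We have $\|g\|_{\rm op}+\|\dot g\|_{\rm op}\le C\rho$ and $\|k\|_2+\|\dot k\|_2+\|\ddot k\|_2\le C\rho$. Hence the bracket and its time derivative are $\cO(\rho\cM)$. Differentiating $e^{\sigma B}$ produces one more factor $\dot B=\cO(\rho\cM)$. With \eqref{eq:TN} we obtain \eqref{eq:Q}. This completes the proof of Theorem \ref{thm:gen}.\qed

\section{Growth of Number of Particles and Energy}

In this section and the next, $n,\Lambda,\xi,t_0$ are as in Proposition \ref{prop:main}. We multiply $Q,Y,Z$ by $\zeta(t/t_0)$, where $\zeta\in C_c^\infty(-2,2)$ equals one on $[-1,1]$. This does not affect the dynamics for $|t|\le t_0$. The bounds \eqref{eq:Q}--\eqref{eq:key} then hold with $\rho$ replaced by $\rho\,{\bf 1}(|t|\le2t_0)$, which we call $\rho$ from now on.

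For a function $F$ of time, with values in $\cF$ or $\cG$, we write $\|F\|_{L^p}\prec\kappa$ if
\[
\|\cM^mF\|_{L^p(\bR,dt)}\le C_me^{C_m\Theta}n^m\kappa\qquad\text{for all }m\ge0 .
\]
In such bounds, a factor $\cM$ costs a factor $n$, and any $L^p$-norm of $\rho$ can be absorbed in the constant.

\begin{prop}\label{prop:growth}
The vector $\xi_t=\cU_2(t)\xi$ satisfies, without any condition on $\eps$,
\[
\|\xi_t\|_{L^\infty}\prec1,\qquad\|\dot\xi_t\|_{L^\infty}+\|\cK\xi_t\|_{L^\infty}\prec\Lambda,\qquad\|A\xi_t\|_{L^2}\prec n^2\Lambda^{1/4}N^{-1/2}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:Q} and Gronwall's lemma, the propagator of $\cK+Q$ is bounded on $D(\cM^m)$ by $C_me^{C_m\Theta}$. This gives the first bound. The derivative $\dot\xi_t$ solves the same equation with source $\dot Q\xi_t$ and initial value $-i(\cK+Q(0))\xi$. Since $n^2\le\Lambda$, we get $\|\dot\xi_t\|_{L^\infty}\prec\Lambda$. The bound for $\cK\xi_t$ follows from the equation.

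For the last bound, let $h=Q\xi_t$ and $w=\xi_t+(\cK+\Lambda)^{-1}h$. Then
\[
(i\partial_t-\cK)w=(\cK+\Lambda)^{-1}(i\dot h+\Lambda h).
\]
We have $\|h\|_{L^1}+\|h\|_{L^\infty}\prec n$ and $\|\dot h\|_{L^1}\prec n\Lambda$. Hence $\cK^{1/4}w(0)$ and the $L^1$-norm of $\cK^{1/4}(i\partial_t-\cK)w$ are both $\prec n\Lambda^{1/4}$. Duhamel's formula and Lemma \ref{lm:smooth} give $\|Aw\|_{L^2}\prec n^2\Lambda^{1/4}N^{-1/2}$. The same lemma gives $\|A(\cK+\Lambda)^{-1}h\|_{L^2}\prec n^2N^{-1/2}$.
\end{proof}

\section{Comparison with the Quadratic Dynamics}\label{s:comp}

\subsection{The free equation with a pair source}

Let $\nu=1/t_0$, and let $\tau$ be the Fourier variable corresponding to $i\partial_t$. Consider $q\in L^2(\bR;\cG)$ with bounded particle number and compact support in $\tau$. We define $\mathsf Sq$ and $\Sigma_\nu q$ through the Fourier multipliers $-(\cK-\tau-i\nu)^{-1}A^*$ and $\Sigma(\tau+i\nu)$. Then $\mathsf Sq$ is smooth in time, with values in $D(\cK^{1/2})$, and
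\begin{equation}\label{eq:S}
(i\partial_t+i\nu-\cK)\mathsf Sq=A^*q,\qquad A\mathsf Sq=-\Sigma_\nu q .
\end{equation}

\begin{lemma}\label{lm:S}
With $\langle\tau\rangle=1+|\tau|$ and constants independent of $\nu$,
\begin{align*}
\|(\Sigma_\nu-\Sigma(-1))q\|_{L^2}&\le CN^{-1}\|\cM^2\langle\tau\rangle^{1/2}q\|_{L^2},\\
\|\mathsf Sq\|_{L^\infty}^2&\le CN^{-1}\|\cM\langle\tau\rangle^{1/2}q\|_{L^2}\,\|\cM q\|_{L^2}.
\end{align*}
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lm:res} and Plancherel's theorem. Since $\Sigma(-1)$ is self-adjoint and acts at fixed time, \eqref{eq:S} implies
\[
\frac d{dt}\|\mathsf Sq\|^2\le2\,|\Im\langle\Sigma_\nu q,q\rangle|=2\,|\Im\langle(\Sigma_\nu-\Sigma(-1))q,q\rangle| .
\]
We integrate from $-\infty$ and use the first bound on each sector.
\end{proof}

\subsection{Construction of the approximate solution}

We set
\[
L=N^{2-\delta}n^{-6},\qquad n_0=nN^{\delta/8},\qquad J=\lceil8/\delta\rceil .
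\]
The assumptions $\Lambda\ge n^3$ and $\eps\le N^{-\delta}$ imply $n^6\le N$, $\Lambda\le N^2$, $L\ge1$, and
\begin{equation}\label{eq:par}
\begin{aligned}
&\Lambda/L\le N^\delta\eps^4\le\eps,&\qquad&Nn^{3/2}/L\le N^\delta\eps^2\le\eps,\\
&n_0^2L^{1/2}N^{-1}\le N^{-\delta/4},&&n^{3/2}L^{1/4}N^{-1/2}=N^{-\delta/4}.
\end{aligned}
\end{equation}
In particular, $X$ and $\dot X$ cost a factor $\rho n^{1/2}$, while $A^*X$ and $A^*\dot X$ cost $\rho Nn^{3/2}$.

Let $\chi$ be a Schwartz function with $\int\chi=1$ and Fourier transform supported in $[-1,1]$. A tilde denotes convolution in time with $L\chi(Lt)$. The operators $\tilde X,\tilde Y,\tilde Z$ satisfy \eqref{eq:YZ}--\eqref{eq:key} with $\rho$ replaced by $L|\chi(L\cdot)|*\rho$. The difference $X-\tilde X$ satisfies the bounds for $\dot X$, with $\rho$ replaced by a function of $L^1$-norm at most $C\Theta/L$. The same is true for $Y-\tilde Y$.

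We start from
\[
u=\Pi\tilde\xi,\qquad\Pi={\bf 1}(\cM\le n_0).
\]
It inherits all the bounds of Proposition \ref{prop:growth}. If $\|F\|_{L^p}\prec\kappa$, then $\|{\bf 1}(\cM>n_0/2)F\|_{L^p}\prec N^{-2}\kappa$, because all moments are controlled. Furthermore,
\[
R_u:=(i\partial_t-\cK-Q)u=\Pi\big(\widetilde{Q\xi}-Q\tilde\xi\big)+[\Pi,Q]\tilde\xi .
\]
The first term is $\prec n^2/L$ in $L^1$, by the bound on $\dot Q$. The second only involves sectors with $\cM>n_0/2$. With \eqref{eq:par} we conclude that
\begin{equation}\label{eq:u}
\|u-\xi_t\|_{L^\infty}+\|R_u\|_{L^1}\prec\eps .
\end{equation}

We now define
\[
q_0=f\tilde Yu,\qquad S_0=\mathsf Sq_0,\qquad F_1=(A+\tilde X)(u+S_0)-q_0,
\]
and, for $l=1,\dots,J$,
\[
q_l=(1+\Sigma_\nu)^{-1}F_l,\qquad S_l=\mathsf Sq_l,\qquad F_{l+1}=\tilde XS_l .
\]
For $N$ large, all these functions are supported in $\cM\le2n_0$ and $|\tau|\le(J+3)L$. On this set, Lemma \ref{lm:res} and \eqref{eq:par} give $\|\Sigma(\tau+i\nu)-\Sigma(-1)\|\le1/2$. Since $\Sigma(-1)\ge0$, the inverse of $1+\Sigma_\nu$ exists there and has norm at most $2$. It also commutes with $\cM$.

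\begin{lemma}\label{lm:it}
We have $\|q_0\|_{L^2}\prec n^{1/2}$ and, for $1\le l\le J$ and $0\le l'\le J$,
\[
\|q_l\|_{L^2}\prec\eps n^{-1/2},\qquad\|S_{l'}\|_{L^\infty}\prec\eps n^{-1}N^{-l'\delta/4}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:YZ} and Proposition \ref{prop:growth}, $\|q_0\|_{L^2}\prec n^{1/2}$ and $\|\dot q_0\|_{L^2}\prec n^{1/2}\Lambda$. Hence $\|\langle\tau\rangle^{1/2}q_0\|_{L^2}\prec n^{1/2}\Lambda^{1/2}$, and Lemma \ref{lm:S} gives
\[
\|S_0\|_{L^\infty}\prec n^{3/2}\Lambda^{1/4}N^{-1/2}\le\eps/n .
\]
Using $1-f=\omega$ and \eqref{eq:S}, we write
\[
F_1=Au+\tilde Zu+\tilde XS_0-(\Sigma(-1)f-\omega)\tilde Yu-(\Sigma_\nu-\Sigma(-1))q_0 .
\]
The first three terms are estimated with Proposition \ref{prop:growth} and \eqref{eq:YZ}. For the fourth we use \eqref{eq:key} and $\|\cK^{1/2}u\|_{L^\infty}\prec\Lambda^{1/2}$, and for the fifth Lemma \ref{lm:S}. We obtain
\[
\|F_1\|_{L^2}\prec n^2\Lambda^{1/4}N^{-1/2}+n^{5/2}\big(\Lambda^{1/2}N^{-1}+N^{-1/2}\big)\le3\eps n^{-1/2}.
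\]
Suppose that $\|F_l\|_{L^2}\prec\kappa$. Then $\|q_l\|_{L^2}\prec\kappa$, and by Lemma \ref{lm:S} and \eqref{eq:par}
\[
\|S_l\|_{L^\infty}\prec nL^{1/4}N^{-1/2}\kappa=n^{-1/2}N^{-\delta/4}\kappa .
\]
Hence $\|F_{l+1}\|_{L^2}\prec N^{-\delta/4}\kappa$. The lemma follows by induction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Let $S=\sum_{l=0}^JS_l$, $q=\sum_{l=0}^Jq_l$ and $\psi=u+S$. By \eqref{eq:u} and Lemma \ref{lm:it}, $\|\psi-\xi_t\|_{L^\infty}\prec\eps$. Since $F_l+AS_l=q_l$ for $l\ge1$, we have
\[
(A+\tilde X)\psi=q+\tilde XS_J .
\]
We insert this identity and \eqref{eq:S} into \eqref{eq:gen}. The terms $A^*q$ cancel. Using also $q_0=f\tilde Yu$, we find for $|t|\le t_0$
\begin{equation}\label{eq:res}
\begin{split}
(i\partial_t-\cL)\psi=\;&R_u-(Q+i\nu-Y^*fY)S-X^*(q-q_0)-Z^*q_0\\
&+Y^*f(Y-\tilde Y)u-(A+X)^*(X-\tilde X)\psi-(A+X)^*\tilde XS_J .
\end{split}
\end{equation}
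We estimate each term in $L^1([-t_0,t_0])$.
\begin{itemize}
\item The first term is $\prec\eps$ by \eqref{eq:u}.
\item The second is $\prec\eps$, since $\|S\|_{L^\infty}\prec\eps/n$ and $\nu t_0=1$.
\item By Cauchy-Schwarz in time, the third is $\prec n^{1/2}\cdot\eps n^{-1/2}=\eps$, and the fourth is $\prec n^{3/2}N^{-1/2}\le\eps$.
\item The fifth and sixth are $\prec Nn^{3/2}/L\le\eps$, by \eqref{eq:AX} and \eqref{eq:par}.
\item The last is $\prec Nn^{3/2}\cdot\eps n^{-1}N^{-J\delta/4}\le\eps$.
\end{itemize}
A priori, \eqref{eq:res} holds in the sense of forms. Its right side is in $\cF$ and continuous in $t$, so the same is true of $(\cK+A^*A)\psi$. Since $V\in L^2$, the operators $\cH_N$ and $\cK$ have the same domain on each sector. Hence $\psi_t\in D(\cK)$.\qed

\section{Optimality of the Estimates}

\begin{proof}[Proof of Theorem \ref{thm:3}]
i) We show that the approximation violates the conservation of $\cN$ by an amount of order one. For $h\in\{0,e^{i\pi/4}\ph\}$, let
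\[
\xi=T_0^*W(h)T_0\Omega=W(\cosh_{k_0}h-\sinh_{k_0}\bar h)\Omega .
\]
Since $\|\nabla k_0\|_{\rm op}\le C$, the orbital on the right is bounded in $H^1$. Hence $\xi$ has the required moments. Up to a phase, $\bU(t)W(h)=W(h_t)\bU(t)$, where $h_0=h$ and
\[
i\partial_th_t=-\Delta h_t+(U*|\ph_t|^2)h_t+2\big(U*\Re(\bar\ph_th_t)\big)\ph_t .
\]
This equation conserves $\Re\langle\ph_t,h_t\rangle$, and
\[
\frac d{dt}\|h_t\|_2^2=4\int\big(U*\Re(\bar\ph_th_t)\big)\,\Im(\bar h_t\ph_t).
\]
For $h=e^{i\pi/4}\ph$ and $t=0$, the right side equals $-2\int(U*|\ph|^2)|\ph|^2$. This converges to a negative number as $N\to\infty$. Since $\|h_t-h\|_2+\|\ph_t-\ph\|_\infty\le C|t|$, we get $\|h_t\|_2^2-\|h\|_2^2\le-c't$ for small $t>0$ and some $c'>0$.

Let $\Psi_t$ and $\Psi_t'$ be the exact and the approximate state. The vector $\Phi_t=\bU(t)T_0\Omega$ is supported on even particle numbers, so
\[
\langle\Psi_t',\cN\Psi_t'\rangle=\|\sqrt N\ph_t+h_t\|_2^2+\langle\Phi_t,\cN\Phi_t\rangle .
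\]
For at least one of the two choices of $h$, this quantity changes by at least $c't/2$ between the times $0$ and $t$. On the other hand, $\langle\Psi_t,\cN\Psi_t\rangle$ is constant. Therefore
\[
c't/2\le\|\Psi_t-\Psi_t'\|\,\big(\|(\cN-N)\Psi_t\|+\|(\cN-N)\Psi_t'\|\big)\le C\sqrt N\,\|E_N(t)\xi\| .
\]

ii) Choose a symmetric, normalized $\phi\in C_c^\infty(\bR^6)$ and $t_1>0$ such that
\[
\kappa:=\big\|\big(e^{-it_1(-\Delta+V(x-y))}-e^{it_1\Delta}\big)\phi\big\|_2>0 .
\]
Let $\xi_N$ be the two-particle vector $N^3\phi(Nx,Ny)$ and let $t=t_1N^{-2}$. By Theorem \ref{thm:gen}, $\cL-\cH_N=\cO(N\cM^2)$ and $\cL_2-\cK=\cO(\cM)$. Duhamel's formula and scaling give $\|E_N(t)\xi_N\|\ge\kappa-C/N$. Since $\|\cD^\theta\xi_N\|\le CN^{\theta/2}$, \eqref{eq:main} requires $\theta\ge\gamma$.
\end{proof}

\appendix

\section{Properties of the Scattering Operator}

We work on the $j$-particle sector. Let $K=-\Delta$ on $L^2(\bR^{3j})$, and put $R(z)=(K-z)^{-1}$, $v_{ab}=v(x_a-x_b)$ and $K_{ab}=-2\Delta_{x_a-x_b}$. Then $A=\binom j2^{1/2}v_{12}$, and
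\begin{equation}\label{eq:Sig}
\Sigma(z)F=\sum_{a<b}v_{12}R(z)v_{ab}F_{ab},
\end{equation}
where $F_{ab}$ is $F$ with its first two arguments taken to be $x_a,x_b$. Recall that $\|v\|_2^2\le C/N$.

\begin{lemma}\label{lm:smooth}
For $\lambda>0$,
\[
\|A(\cK+\lambda)^{-1}\|\le CjN^{-1/2}\lambda^{-1/4},\qquad\|Ae^{-it\cK}\psi\|_{L^2(dt)}\le CjN^{-1/2}\|\cK^{1/4}\psi\| .
\]
\end{lemma}

\begin{proof}
The Hilbert-Schmidt norm of $v(-2\Delta+\lambda)^{-1}$ is $C\|v\|_2\lambda^{-1/4}$. Polar coordinates in momentum space and Plancherel's theorem in $t$ give $\int dt\,|e^{2it\Delta}h(r)|^2\le C\|(-\Delta)^{1/4}h\|_2^2$ for every $r\in\bR^3$. Hence, on $L^2(\bR^{3j})$,
\begin{equation}\label{eq:kato}
\|v_{ab}(K+\lambda)^{-1}\|\le C\|v\|_2\lambda^{-1/4},\qquad\int dt\,\|v_{ab}e^{-itK_{ab}}F\|^2\le C\|v\|_2^2\,\|K_{ab}^{1/4}F\|^2 .
\end{equation}
The lemma follows, because $K-K_{ab}\ge0$ commutes with $v_{ab}$ and $K_{ab}$.
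\end{proof}

\begin{lemma}\label{lm:res}
For $\Im z>0$ we have $\|\Sigma(z)-\Sigma(-1)\|\le Cj^2N^{-1}(1+|z|)^{1/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:kato} and the resolvent identity, $\|v_{12}(R(i)-R(-1))v_{ab}\|\le C\|v\|_2^2$. With $\lambda=2|z|+2$, it therefore suffices to show that
\begin{equation}\label{eq:pair}
\|v_{12}(R(z)-R(i))v_{ab}\|\le C\|v\|_2^2\,\lambda^{1/2}.
\end{equation}
By approximation we may assume that $v$ is bounded. We use
\begin{equation}\label{eq:time}
R(z)-R(i)=i\int_0^\infty(e^{izt}-e^{-t})e^{-itK}dt,\qquad|e^{izt}-e^{-t}|\le\min(2,\lambda t).
\end{equation}

Suppose first that the two pairs intersect. We claim that $\|v_{12}e^{-itK}v_{ab}\|\le C\|v\|_2^2\,t^{-3/2}$. For $\{a,b\}=\{1,2\}$, we bound the norm of $ve^{2it\Delta}v$ by its Hilbert-Schmidt norm. For $\{a,b\}=\{1,3\}$, we commute $e^{it\Delta_3}$ to the left and $e^{it\Delta_2}$ to the right, and bound $v_{12}e^{it\Delta_1}v_{13}$ in the same way at fixed $x_2,x_3$. The other intersecting pairs are equivalent to this one. Now \eqref{eq:pair} follows from \eqref{eq:time}.

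Suppose next that the pairs are disjoint. Let $\Pi_{ab}={\bf 1}(K_{ab}\le\lambda)$. On the range of $1-\Pi_{12}\Pi_{ab}$ we have $K\ge\lambda$, and so $|R(z)-R(i)|\le C\lambda(K+\lambda)^{-2}$. This part is controlled by the first bound in \eqref{eq:kato}. For the remaining part, we commute operators that act on different variables and find
\[
|\langle F',v_{12}\Pi_{12}\Pi_{ab}e^{-itK}v_{ab}F\rangle|\le\|v_{ab}e^{itK_{ab}}\Pi_{ab}F'\|\;\|v_{12}e^{-itK_{12}}\Pi_{12}F\| .
\]
By the second bound in \eqref{eq:kato}, the time integral of the right side is at most $C\|v\|_2^2\lambda^{1/2}\|F'\|\|F\|$.
\end{proof}

\begin{lemma}\label{lm:static}
Let $\tn G=\sup_r(\|G\|_r+\|\nabla G\|_r)$, where $\nabla$ acts on all $3j$ variables. Then
\begin{align}
\sup_r\|R(-1)V_NfG-\omega G\|_r&\le CN^{-1}\tn G,\label{eq:diag}\\
\|(\Sigma(-1)f-\omega)vG\|&\le Cj^2N^{-3/2}\tn G .\label{eq:full}
\end{align}
\end{lemma}

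\begin{proof}
Put $D=((K-K_{12}+1)/2)^{1/2}$, an operator acting on the variables other than $r$. Then
\[
(R(-1)V_NfG-\omega G)(r)=\int dr'\,\frac{(V_Nf)(r')}{8\pi|r-r'|}\Big[e^{-|r-r'|D}G(r')-G(r)\Big].
\]
The bracket has norm at most $C|r-r'|\,\tn G$. This proves \eqref{eq:diag}, which takes care of the term $\{a,b\}=\{1,2\}$ in \eqref{eq:Sig}.

For the other terms, by Minkowski's inequality it suffices to show that
\begin{equation}\label{eq:off}
\|R(-1)\,\delta(x_a-x_b-r')\,G_{ab}\|_r\le C\tn G\qquad\text{for all }r,r'.
\end{equation}
We may assume that $2\notin\{a,b\}$, $b=3$, and $a\in\{1,4\}$. We pass to momentum space. The modulus of the Fourier transform of $\delta(x_a-x_3-r')G_{a3}$ depends on $p_a,p_3$ only through $p_a+p_3$. Restricting to $x_1-x_2=r$ means integrating over $p_2$ at fixed $p_1+p_2$, up to a phase.

If $a=1$, we fix $p_1+p_2+p_3$ and the momenta $p_l$ with $l\ge4$. If $a=4$, we fix $p_1+p_2$, $p_3+p_4$ and the momenta $p_l$ with $l\ge5$. In both cases the input is then a function $h(p_2)$, and the output is a function of $p_3$ bounded by $C\int dp_2\,(p_2^2+p_3^2)^{-1}|h(p_2)|$. The kernel $|p_2|^{-1}(p_2^2+p_3^2)^{-1}$ defines a bounded operator on $L^2(\bR^3)$, by the Schur test with weight $|p|^{-3/2}$. Hence the output has norm at most $C\||p_2|h\|_2$. Integrating over the fixed momenta gives \eqref{eq:off}.
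\end{proof}

\section{Properties of Nonlinear Schr\"odinger Equations}

\begin{prop}\label{prop:NLS}
For $N$ large, \eqref{eq:NLS} has a global solution in $C(\bR;H^4)$. Uniformly in $N$ and $t$,
\[
\|\ph_t\|_{H^4}+\|\dot\ph_t\|_{H^2}+\|\ddot\ph_t\|_2+\|\rho\|_{L^2(\bR)}\le C,\qquad\|\dot\ph_t\|_\infty\le C\rho(t)\le C .
\]
If $\ph\in W^{2,1}$, then also $\|\rho\|_{L^1(\bR)}\le C$.
\end{prop}

\begin{proof}
We use two known results. The first is the Strichartz estimate \cite{KT}: on a time interval starting at $t_1$,
\[
\|w\|_{L^\infty H^m}+\|w\|_{L^2W^{m,6}}\le C\|w(t_1)\|_{H^m}+C\|(i\partial_t+\Delta)w\|_{L^1H^m}.
\]
The second is that, for $\sigma\ge0$ and $H^1(\bR^3)$ data, the solution of $i\partial_t\phi=-\Delta\phi+\sigma|\phi|^2\phi$ is global and belongs to $L^2(\bR;W^{1,6})\subset L^2(\bR;L^\infty)$; see \cite{GV85,CKSTT}. In addition, the product rule in $H^m$, applied to translates, gives
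\begin{equation}\label{eq:tri}
\|(U*(u_1u_2))u_3\|_{H^m}\le C\|U\|_1\sum_i\|u_i\|_{H^m}\prod_{l\ne i}\|u_l\|_\infty .
\end{equation}
The same bound holds for the local nonlinearity. By Gronwall's lemma, a bound in $L^2L^\infty$ thus implies a bound in $L^\infty H^4$, for both equations.

Let $\sigma=\lim_N\int U$. The limit exists: $\int U$ is independent of $N$ if $\beta=1$, and $\omega\le CN^{\beta-1}$ if $\beta<1$. Take $\phi_0=\ph$. Since $U$ is supported in $|x|\le CN^{-\beta}$,
\[
\|(U*|\phi|^2-\sigma|\phi|^2)\phi\|_{L^1H^2}\le C\Big(N^{-\beta}+\Big|\sigma-\int U\Big|\Big)\|\phi\|_{L^2L^\infty}^2\|\phi\|_{L^\infty H^3}\to0 .
\]
Divide $\bR_+$ into finitely many intervals on which $\|\phi\|_{L^2L^\infty}\le\eta$, with $\eta$ small. Let $w=\ph_t-\phi_t$. On such an interval, $y=\|w\|_{L^\infty H^2}+\|w\|_{L^2L^\infty}$ satisfies
\[
y\le C\|w(t_1)\|_{H^2}+o(1)+C(\eta y+y^2+y^3).
\]
A continuity argument and induction over the intervals give $y=o(1)$. Negative times are treated in the same way. Hence $\ph_t$ is bounded in $L^2L^\infty$, and therefore in $L^\infty H^4$. By the Strichartz estimate it is bounded in $L^2W^{4,6}\subset L^2W^{2,\infty}$. The bounds on the time derivatives follow from \eqref{eq:NLS}.

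For the last claim we split Duhamel's formula at $t-s=M$, in the spirit of \cite{LS,GM}. The nonlinearity is bounded by $C\rho$ in $W^{2,1}$ and by $C\rho^2$ in $H^4\subset W^{2,\infty}$. The dispersive estimate therefore gives, for $t\ge0$,
\[
\rho(t)\le C(1+t)^{-3/2}+C\int_0^{(t-M)_+}\frac{\rho(s)\,ds}{(t-s)^{3/2}}+C\int_{(t-M)_+}^t\rho(s)^2ds .
\]
Hence $\int_0^{t_1}\rho\le C+CM^{-1/2}\int_0^{t_1}\rho+CM$ for all $t_1>0$. We conclude by choosing $M$ large.
\end{proof}

\section{Properties of the Operator $k_t$}

\begin{lemma}\label{lm:k}
Let $p$, $s$ and $b=s+N\omega\,\ph_t\otimes\ph_t$ be as in Section 3.2.
\begin{itemize}
\item[i)] $\|\ddot k\|_2\le C\rho$, and $\|h\|_2+\sup_x\|h(x,\cdot)\|_2\le C\rho$ for $h\in\{k,p,s,\dot k,\dot p,\dot s\}$.
\item[ii)] $\sup_r(\|b\|_r+\|\dot b\|_r)\le C\rho$.
\item[iii)] $\|\nabla p\|_2+\|\nabla s\|_2\le C\sqrt N$ and $\|\nabla k\|_{\rm op}\le C$. For $0\le\sigma<1/2$, $\||\nabla_x|^\sigma s\|_2\le C_\sigma$.
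\end{itemize}
\end{lemma}

\begin{proof}
Since $(1-2\Delta)^{-1}\delta\in L^2(\bR^3)$, we have $\|R(-1)UG\|_2\le C\sup_r\|G\|_r$ on $L^2(\bR^6)$. We apply this to $G=\ph_t\otimes\ph_t$ and its first two time derivatives, and use Proposition \ref{prop:NLS}. This bounds the $L^2$-norms of $k,\dot k,\ddot k$. Since $R(-1)$ has a positive kernel,
\[
|k(x,y)|+|\dot k(x,y)|\le C\rho^2\,((1-2\Delta)^{-1}U)(x-y)\le CN\omega(x-y).
\]
The middle expression has $L^2$-norm at most $C\rho^2$. The claims in i) for $p$ and $s$ follow from their power series.

For ii), we apply \eqref{eq:diag} to $G=\ph_t\otimes\ph_t$ and to $\dot G$; both satisfy $\tn\cdot\le C\rho$. This bounds $k+N\omega G$ and its derivative. The power series shows that $s-k$ and its derivative are bounded pointwise by $C\kappa(x)\kappa(y)$, where $\kappa(x)=\|k(x,\cdot)\|_2+\|\dot k(x,\cdot)\|_2$. By i), $\|\kappa\|_2+\|\kappa\|_\infty\le C\rho$.

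For iii), note that $\|\nabla k\|_2^2\le|\langle g,k\rangle|\le C\|k\|_\infty\le CN$. Moreover,
\[
|\hat k(p_1,p_2)|\le C\,\frac{(|\hat\ph_t|*|\hat\ph_t|)(p_1+p_2)}{1+p_1^2+p_2^2},
\]
and the numerator is bounded in $L^1\cap L^2(\bR^3)$. The Schur test gives $\|\nabla k\|_{\rm op}\le C$, and integration gives $\||\nabla_x|^\sigma k\|_2\le C_\sigma$. These bounds carry over to $p$ and $s$ through the power series.
\end{proof}

We finally check that the initial data of \cite{BCS} are covered. Let $V$ be smooth and $0<\beta<1$. The transformation $T'$ used there has the kernel
\[
k'(x,y)=-N\omega_\ell(x-y)\,\ph^2((x+y)/2).
\]
Here $f_\ell=1-\omega_\ell$ is the Neumann ground state of $-\Delta+V_N/2$ on a ball of fixed radius $\ell$, with eigenvalue $\lambda_\ell$, extended by $1$. By \cite[Lemma 2.1]{BCS}, $0\le f_\ell\le1$, $N\lambda_\ell\le C$, $N\omega_\ell\le C/|x|$ and $N|\nabla\omega_\ell|\le C/|x|^2$.

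\begin{lemma}\label{lm:BCS}
We have $T'\xi=T_0\xi'$, where $\langle\xi',(\cK+\cM^m)\xi'\rangle\le C_m\langle\xi,(\cK+\cM^m)\xi\rangle$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $H=1-\Delta_x-\Delta_y+V_N(x-y)$, $G=\ph\otimes\ph$ and $k=k_0$. Then $Hk+NV_NG=V_N(k+N\omega G)$, and $\|v(k+N\omega G)\|_2\le C$ by \eqref{eq:diag}. The Neumann equation gives
\[
Hk'+NV_NG=NV_N\big(G-\ph^2((x+y)/2)\big)+O_{L^2}(1).
\]
The first term on the right is bounded in $L^2$ by $C\|NV_N|x|^2\|_2\le C$. Testing the difference of the two equations with $k-k'$, we obtain $\|k-k'\|_{H^1}\le C$. The Schur test also gives $\|\nabla k'\|_{\rm op}\le C$.

Conjugation with $T_0^*T'$ maps $a$ to $\mathsf ca+\mathsf sa^*$, where
\[
\mathsf c=\cosh_k\cosh_{k'}-\sinh_k\overline{\sinh_{k'}},\qquad\mathsf s=\cosh_k\sinh_{k'}-\sinh_k\overline{\cosh_{k'}} .
\]
The power series of $\mathsf c-1$ and of $\mathsf s-(k'-k)$ contain only products of at least two factors $k,k'$ or their conjugates. Hence $\nabla(\mathsf c-1)$ and $\nabla\mathsf s$ are bounded in Hilbert-Schmidt norm. This gives $\langle\xi',\cK\xi'\rangle\le C\langle\xi,(\cK+\cM)\xi\rangle$. The moments of $\cM$ are controlled as in \eqref{eq:TN}.
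\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBM} N.~Benedikter, C.~Boccato, U.~Morellini. Norm approximation with linear growth of error for bosonic dynamics in the mean-field regime. arXiv:2611.23493.
\bibitem{BdOS} N.~Benedikter, G.~de Oliveira, B.~Schlein. Quantitative derivation of the Gross-Pitaevskii equation. \emph{Comm. Pure Appl. Math.} \textbf{68} (2015).
\bibitem{BCS} C.~Boccato, S.~Cenatiempo, B.~Schlein. Quantum many-body fluctuations around nonlinear Schr\"odinger dynamics. arXiv:1509.03837.
\bibitem{BK} C.~Brennecke, W.~Kroschinsky. Derivation of the Gross-Pitaevskii dynamics through renormalized excitation number operators. arXiv:2407.10650.
\bibitem{BNNS} C.~Brennecke, P.~T.~Nam, M.~Napi\'orkowski, B.~Schlein. Fluctuations of $N$-particle quantum dynamics around the nonlinear Schr\"odinger equation. arXiv:1710.09743.
\bibitem{COS} C.~Caraci, J.~Oldenburg, B.~Schlein. Quantum fluctuations of many-body dynamics around the Gross-Pitaevskii equation. arXiv:2308.11687.
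\bibitem{CLS} L.~Chen, J.~O.~Lee, B.~Schlein. Rate of convergence towards Hartree dynamics. \emph{J. Stat. Phys.} \textbf{144} (2011).
\bibitem{CDGMZ} J.~Chong, X.~Dong, M.~Grillakis, M.~Machedon, Z.~Zhao. Global uniform in $N$ estimates for solutions of a system of Hartree-Fock-Bogoliubov type in the case $\beta<1$. arXiv:2203.05447.
\bibitem{CZ} J.~Chong, Z.~Zhao. Dynamical Hartree-Fock-Bogoliubov approximation of interacting bosons. arXiv:1711.00610.
\bibitem{CZW} M.~Chueng, K.~Zhu, H.~Wang. Quantum fluctuations in Bose-Einstein condensates: microscopic correlations and moment bounds. arXiv:2610.06367.
\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\bR^3$. \emph{Comm. Pure Appl. Math.} \textbf{57} (2004).
\bibitem{FKS} J.~Fr\"ohlich, A.~Knowles, S.~Schwarz. On the mean-field limit of bosons with Coulomb two-body interaction. \emph{Comm. Math. Phys.} \textbf{288} (2009).
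\bibitem{GV} J.~Ginibre, G.~Velo. The classical field limit of scattering theory for nonrelativistic many-boson systems. I, II. \emph{Comm. Math. Phys.} \textbf{66} and \textbf{68} (1979).
\bibitem{GV85} J.~Ginibre, G.~Velo. Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations. \emph{J. Math. Pures Appl.} \textbf{64} (1985).
\bibitem{GM} M.~Grillakis, M.~Machedon. Pair excitations and the mean field approximation of interacting bosons, I. \emph{Comm. Math. Phys.} \textbf{324} (2013).
\bibitem{GMM} M.~Grillakis, M.~Machedon, D.~Margetis. Second-order corrections to mean-field evolution of weakly interacting bosons. I. \emph{Comm. Math. Phys.} \textbf{294} (2010).
\bibitem{Hepp} K.~Hepp. The classical limit for quantum mechanical correlation functions. \emph{Comm. Math. Phys.} \textbf{35} (1974).
\bibitem{Hu} X.~Huang. Global uniform in $N$ estimates for solutions of a system of Hartree-Fock-Bogoliubov type in the Gross-Pitaevskii regime. arXiv:2206.06269.
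\bibitem{IO} R.~J.~Iorio, M.~O'Carroll. Asymptotic completeness for multi-particle Schr\"odinger Hamiltonians with weak potentials. \emph{Comm. Math. Phys.} \textbf{27} (1972).
\bibitem{Kato} T.~Kato. Wave operators and similarity for some non-selfadjoint operators. \emph{Math. Ann.} \textbf{162} (1966).
\bibitem{KT} M.~Keel, T.~Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} \textbf{120} (1998).
\bibitem{LNS} M.~Lewin, P.~T.~Nam, B.~Schlein. Fluctuations around Hartree states in the mean-field regime. arXiv:1307.0665.
\bibitem{LS} J.-E.~Lin, W.~Strauss. Decay and scattering of solutions of a nonlinear Schr\"odinger equation. \emph{J. Funct. Anal.} \textbf{30} (1978).
\bibitem{NN} P.~T.~Nam, M.~Napi\'orkowski. A note on the validity of Bogoliubov correction to mean-field dynamics. arXiv:1604.05240.
\bibitem{NNRT} P.~T.~Nam, M.~Napi\'orkowski, J.~Ricaud, A.~Triay. Optimal rate of condensation for trapped bosons in the Gross-Pitaevskii regime. \emph{Anal. PDE} \textbf{15} (2022).
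\bibitem{NRS} P.~T.~Nam, S.~Rademacher, A.~Soffer. Dispersive estimates and long-time validity for Bogoliubov dynamics of interacting Bose gases. arXiv:2511.12748.
\end{thebibliography}
\end{document}
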